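\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{assu}[theo]{Assumption}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\pd}{\partial}
\newcommand{\vps}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\Bu}{\mathbf{u}}
\newcommand{\Bv}{\mathbf{v}}
\newcommand{\Bw}{\mathbf{w}}
\newcommand{\Bn}{\mathbf{n}}
\newcommand{\Bt}{\mathbf{t}}
\newcommand{\Be}{\mathbf{e}}
\newcommand{\Bf}{\mathbf{f}}
\newcommand{\Bk}{\mathbf{k}}
\newcommand{\BD}{\mathbf{D}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\BG}{\mathbf{G}}
\newcommand{\BN}{\mathbf{N}}
\newcommand{\BS}{\mathbf{S}}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\BT}{\mathbf{T}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
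\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ta}{\widetilde\alpha}
\newcommand{\tr}{\widetilde\varrho}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}

\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\begin{document}
\title[Breakup of a gas thread in a Navier-Stokes liquid]
{Rayleigh-Plateau breakup of a gas thread in a Navier-Stokes liquid: from the cylinder to pinch-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that the Rayleigh-Plateau instability leads to a change of topology in finite time
for the free boundary Navier-Stokes equations with surface tension.
The liquid fills the unbounded domain outside a periodic axisymmetric thread of gas, and there is no external force.
For every cylindrical thread of large Ohnesorge number, we construct a solution which leaves the cylinder at $t=-\infty$ and pinches off.
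We also show that a sufficiently thin thread of any non-cylindrical profile pinches off for an open set of initial velocities,
and we find its breakup time and final shape to leading order.
In both cases the neck radius is asymptotic to $\sigma(T-t)/(2\mu)$.
\end{abstract}

\maketitle

\section{Introduction and main results}
\subsection{Introduction}
Let $\BT=\BR/\mathbf{Z}$, and let $r$ and $z$ be the radial and axial coordinates of $\BR^2\times\BT$.
For a positive function $h=h(z,t)$, we set
$$
\Omega_t=\{r>h(z,t)\},\quad \Gamma_t=\{r=h(z,t)\}.
$$
A liquid of density $\rho$ and viscosity $\mu$ occupies $\Omega_t$.
The thread $\{r<h\}$ contains an incompressible gas whose density and viscosity are neglected,
and $\sigma$ is the coefficient of surface tension.
We take the period $L$ as the unit of length and $\sigma/(2\mu)$ as the unit of velocity.
The motion is then governed by
\begin{equation}\label{NS}
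\left\{\begin{aligned}
\varrho(\pd_t\Bu+\Bu\cdot\nabla\Bu)&=\dv\BS(\Bu,p),\quad \dv\Bu=0 &&\text{in $\Omega_t$,}\\
\BS(\Bu,p)\Bn&=2H\Bn &&\text{on $\Gamma_t$,}\\
h_t&=\Bu\cdot(\Be_r-h_z\Be_z) &&\text{on $\Gamma_t$.}
\end{aligned}\right.
\end{equation}
Here $\varrho=\rho\sigma L/(2\mu^2)$ is the Reynolds number, $\BS(\Bu,p)=2\BD\Bu-p\mathbf{I}$,
$\BD\Bu$ is the symmetric part of $\nabla\Bu$, $\Bn$ is the unit normal pointing into the liquid, and
$$
H=\frac{1}{h(1+h_z^2)^{1/2}}-\frac{h_{zz}}{(1+h_z^2)^{3/2}}.
$$
The pressure $p$ is measured from the uniform pressure of the gas.
All velocities have the form $\Bu=U(r,z,t)\Be_r+V(r,z,t)\Be_z$ and finite energy per period.
Their flux through $\Gamma_t$ therefore vanishes, and $\vps=\|h(t)\|_{L_2(\BT)}$ is conserved.

The system \eqref{NS} is the gas-liquid case of the two-phase Navier-Stokes equations, with a non-compact interface.
Strong solutions of such systems are constructed by eliminating the pressure through a weak elliptic problem.
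Saito and Zhang \cite{SZ} solved that problem for two phases in unbounded domains,
with a view to local and global solvability.
The local theory is now well developed, and global solutions are known near stable equilibria
(cf. \cite{Be,DS,PS,SS,Sh}).
This leaves the question of what happens to a strong solution near an \emph{unstable} equilibrium.
The classical example is the cylinder $\Bu=0$, $h=\vps$, which is observed to break into bubbles.
Our purpose is to derive this breakup from \eqref{NS}.

Let us recall what is known.
The linear instability goes back to Rayleigh \cite{Ra} and Tomotika \cite{To}.
Pinch-off has been studied extensively through formal asymptotics and one-dimensional models (cf. \cite{Eg,EF}).
For a bubble in a viscous liquid, Doshi et al. \cite{Do} found by experiment, computation, and asymptotics
that the neck closes with the speed $\sigma/(2\mu)$ and remembers its initial shape (cf. also \cite{BWT}).
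The corresponding long-wave model, which is explicitly solvable (cf. \cite{Do,Ha}), reads
\begin{equation}\label{model}
h_t=Ph-1,\quad P=\bar h/\vps^2,\quad \bar h=\int_\BT h\,dz.
\end{equation}

For the full Navier-Stokes equations, splash singularities were constructed in \cite{CCFGG,CS} when $\sigma=0$
and by Giga and Gu \cite{GG} when $\sigma>0$.
There a prepared velocity pushes two parts of the boundary together, and the curvature stays bounded.
For inviscid fluids, see the recent results on corners \cite{Ca} and on the collapse of cavities \cite{LY}.
We know of no published proof of pinch-off for \eqref{NS}.

At pinch-off the curvature is unbounded, so that the constants of the maximal regularity theory degenerate.
We use instead the scale invariant quantity $\int h\kappa^2\,ds$, where $\kappa$ is the curvature of the meridian.
The boundary conditions give an exact formula for its time derivative in terms of the vorticity,
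and a Rellich identity shows that the principal part of this formula is negative definite.
The resulting estimate is independent of the neck radius.

\medskip
\noindent
{\bf Notation.}
The symbol $\iint$ denotes integration with respect to $dr\,dz$, over $\{r>h(z),\,z\in\BT\}$ unless indicated otherwise.
Norms on $\Omega_t$ refer to the measure $r\,dr\,dz$, and $\|\cdot\|$ is the $L_2$ norm.
The spaces $H^s$ are based on $L_2$, and $\|\cdot\|_s$ is the norm of $H^s(\BT)$.
Coordinates written as subscripts denote derivatives.
On the meridian $r=h(z)$, with arc length $s$, we set
\begin{gather*}
\eta=h_z=\tan\theta,\quad \kappa=\theta_s,\quad
\Bt=\sin\theta\,\Be_r+\cos\theta\,\Be_z,\quad \Bn=\cos\theta\,\Be_r-\sin\theta\,\Be_z,\\
|g|_2=\Big(\int g^2\,ds\Big)^{1/2},\quad |g|_4=\Big(\int hg^4\,ds\Big)^{1/4},\quad m=\min h.
\end{gather*}
Thus $H=h^{-1}\cos\theta-\kappa$. Functions on the meridian are regarded as functions of $z$.
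The quantities $\bar h$ and $P$ are always defined as in \eqref{model}, so that $0<P\le1/\vps$.
We fix a smooth function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\subsection{Main results}
The initial data are taken as follows.

\begin{assu}\label{assu:data}
\begin{enumerate}[{\rm (a)}]
\item $h_0\in H^{5/2}(\BT)$ and $h_0>0$.
\item $\Bu_0=U_0\Be_r+V_0\Be_z\in H^2(\Omega_0)$ is axisymmetric and $\dv\Bu_0=0$.
\item $\Bt\cdot(\BD\Bu_0)\Bn=0$ on $\Gamma_0$.
\end{enumerate}
\end{assu}

Such data generate a unique maximal strong solution, which is smooth for $t>0$ (Lemma \ref{lemm:local} below).
We say that a solution \emph{pinches off at time $T<\infty$} if, as $t\uparrow T$,
the function $h(t)$ converges uniformly to a Lipschitz function $h(T)\not\equiv0$ and
\begin{equation}\label{law}
\frac{m(t)}{T-t}\to1.
\end{equation}
In physical units \eqref{law} reads $m(t)\sim\sigma(T-t)/(2\mu)$.
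In particular, the principal curvature $1/m$ at the neck blows up.

Our first result connects the cylinder to the singularity.

\begin{theo}\label{theo:main}
There is an absolute constant $c_0>0$ such that, whenever $0<\vps\le\varrho\le c_0$,
the system \eqref{NS} has a smooth solution on $-\infty<t<0$ with the following properties.
\begin{enumerate}[$(1)$]
\item {\bf Instability}.
For every $j$, $\|\Bu(t)\|_{H^1}+\|h(t)-\vps\|_{C^j(\BT)}=O(e^{3t/(4\vps)})$ as $t\to-\infty$.
\item {\bf Pinch-off}.
The solution pinches off at time $0$.
\end{enumerate}
\end{theo}

For a cylinder of physical radius $R=\vps L$, one has $\vps\varrho=\rho\sigma R/(2\mu^2)$, and $L$ can be chosen so that $\vps=\varrho$.
Hence every gas cylinder with $\rho\sigma R/(2\mu^2)\le c_0^2$ is broken in finite time by arbitrarily small smooth disturbances.

Our second result treats arbitrary profiles and does not require $\varrho$ to be small.
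Given $h_0$, we set $\vps=\|h_0\|_0$, $m_0=\min h_0$, $\varsigma=\|h_0-\bar h_0\|_0$, and
$$
\Bu^\flat=\frac{\chi(r)\psi(z)}{r}\Be_r-\frac{\chi'(r)}{r}\Big(\int_0^z\psi\Big)\Be_z,\quad
\psi=\frac{\bar h_0}{\vps^2}h_0^2-h_0.
$$
This is the velocity suggested by \eqref{model}.

\begin{theo}\label{theo:main2}
Let $K\ge3$ and $\gamma\in(0,1)$. There is $c=c(K,\gamma)>0$ with the following property.
Suppose that Assumption $\ref{assu:data}$ holds and that
\begin{equation}\label{hyp}
\begin{gathered}
\vps\le c,\quad \vps\le\varrho\le K,\quad \|h_0\|_2\le K\vps,\quad \varsigma\ge\vps/K,\\
\|\Bu_0\|_{H^1}\le K,\quad \varrho\|\Bu_0-\Bu^\flat\|_{H^1}\le c.
\end{gathered}
\end{equation}
\begin{enumerate}[$(1)$]
\item {\bf Pinch-off}.
The solution pinches off at its maximal time $T$, and $|h_z|\le\gamma$ on $[0,T)$.
\item {\bf Breakup time}.
$$
\Big|\frac T\vps-\arsinh\frac{\bar h_0}{\varsigma}+\arsinh\frac{\bar h_0-m_0}{\varsigma}\Big|\le\gamma.
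$$
\item {\bf Final shape}.
$$
\Big\|\frac{h(T)}{\vps}-\frac{h_0-m_0}{\|h_0-m_0\|_0}\Big\|_0\le\gamma.
$$
\end{enumerate}
\end{theo}

\begin{rema}
(1) One has $\|\Bu^\flat\|_{H^1}\le2$ for small $\vps$ (see Section \ref{sec:proof}).
Thus $\Bu_0=0$ is admissible when $\varrho$ is small.
For arbitrary $\varrho$, any $\Bu_0$ close to $\Bu^\flat$ in $H^1$ is admissible,
and the fields satisfying Assumption \ref{assu:data} are dense among the solenoidal fields of $H^1$ with our symmetry.
The singularity is stable, because \eqref{hyp} involves only the norms of $H^1\times H^2$.

(2) We do not treat non-axisymmetric disturbances or a viscous inner phase.
In the latter case the last stage of the breakup is expected to differ from \eqref{law} (cf. \cite{Do}).
\end{rema}

The rest of the paper is arranged as follows.
Section \ref{sec:pre} collects inequalities whose constants do not depend on the neck radius.
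Section \ref{sec:curv} estimates the curvature in terms of the acceleration of the liquid,
and Section \ref{sec:acc} estimates the acceleration.
Section \ref{sec:cyl} constructs the solution issuing from the cylinder and follows it up to a relative amplitude independent of $\vps$.
Section \ref{sec:proof} proves Theorems \ref{theo:main} and \ref{theo:main2}.
The local theory is given in the appendix.

\section{Preliminaries}\label{sec:pre}
By a solution on $[0,T)$ we mean that, on each $(0,T')$ with $T'<T$,
the function $h>0$ belongs to $L_3(H^{5/2})\cap H^1_3(H^{3/2})$,
$\Bu$ is the restriction of a field in $L_3(H^2)\cap H^1_3(L_2)$, and $\nabla p\in L_3(L_2)$.
Here the outer space refers to time.
In particular, $(\Bu,h)$ is continuous in $H^1\times H^2$.
The next lemma is proved in the appendix.

\begin{lemm}\label{lemm:local}
Suppose that Assumption $\ref{assu:data}$ holds.
\begin{enumerate}[$(1)$]
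\item
The system \eqref{NS} has a unique maximal solution on some $[0,T)$.
For $t>0$ it is smooth, and all derivatives of $\Bu$ and $\nabla p$ belong to $L_2(\Omega_t)$.
\item
If $T<\infty$, then
$\sup_{t<T}(m^{-1}+\|h\|_2+\|\Bu\|_{H^1})+\int_0^T\|\Bu\|_{H^2}^2\,dt=\infty$.
\end{enumerate}
\end{lemm}

Let us define
$$
E=\int h\kappa^2\,ds,\quad \CE=E+\frac1\vps\int\theta^2\,ds,\quad J=\int\frac{\theta^4}{h}\,ds.
$$
Up to the end of Section \ref{sec:acc}, we work under

\begin{assu}\label{assu:thin}
$\|h\|_0=\vps$, $0<h\le M\vps\le\delta/4$, $|\eta|\le\delta\le1/10$, and $\CE\le\delta^3$.
\end{assu}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ with $C$ depending only on $M$.
Integration by parts gives $\int\eta^4h^{-2}dz=3\int\eta^2\eta_zh^{-1}dz$, as in Bernis' inequality \cite{Ber}.
Since $\theta$ vanishes somewhere, we may also integrate $(\theta^4/h)_s$ and $(\theta^3)_s$ from a zero. This yields
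\begin{equation}\label{bernis}
|\theta^2/h|_2\lesssim|\kappa|_2,\quad \sup\theta^4/h\lesssim|\kappa|_2^2,\quad
|\theta^2/h|_4\lesssim|\kappa|_2,\quad \sup|\theta|^3\le3(JE)^{1/2}.
\end{equation}

For $g=g(r,z)$, let $\langle g\rangle$ be its mean over $\{1/2<r<1\}$, and set
$$
N(g)^2=\iint_{r<1}h|\nabla g|^2+\Big(\iint_{r<1}\frac{h^2}{r^2}g^4\Big)^{1/2}.
$$
Note that $N(1)\lesssim\vps^{1/4}$.

\begin{lemm}\label{lemm:N}
There hold the estimates
$$
|g|_4\lesssim N(g),\qquad
|\theta g|_2^2+\iint_{r<2h}\Big(\frac{\theta^2}{h}+h\kappa^2\Big)g^2\lesssim\delta N(g)^2.
$$
\end{lemm}

\begin{proof}
Divide $\BT$ into intervals $I$ on which $h$ is comparable with $|I|$.
The sets $Q=\{z\in I,\,h<r<2h\}$ are uniformly bi-Lipschitz to squares.
By the trace theorem, the mean of $g^4$ over the side $r=h$ of $Q$, or over a segment $z={\rm const}$ in $Q$,
is bounded by $C(\iint_Q|\nabla g|^2)^2+C|I|^{-2}\iint_Qg^4$. Hence
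$$
|g|_4^2+\sup_z\int_h^{2h}g^2\,dr\lesssim N(g)^2.
$$
This gives the first estimate and bounds the term containing $h\kappa^2$ by $CEN(g)^2$.

Next, let $\check g(z)=\delta\int_{1/\delta}^{2/\delta}g(yh(z),z)\,dy$.
Since $|y\eta|\le2$ and $yh\le1/2$ here, H\"older's inequality gives
$$
\int h^2\check g_z^2\,dz\lesssim\delta N(g)^2,\quad
\int h\check g^4\,dz\lesssim\frac{N(g)^4}{\delta},\quad
\int\sup_{h\le r\le2h}|g-\check g|^2\,dz\lesssim\frac{N(g)^2}{\delta}.
$$
From $\int\eta^2\check g^2dz=-\int h\eta_z\check g^2dz-2\int h\eta\check g\check g_z\,dz$, we obtain
$$
\int\eta^2\check g^2\,dz\lesssim\big((E/\delta)^{1/2}+\delta\big)N(g)^2\lesssim\delta N(g)^2.
$$
As $\eta^2\le\delta^2$, it follows that $\int\eta^2\sup_{h\le r\le2h}g^2\,dz\lesssim\delta N(g)^2$.
This bounds the remaining terms.
\end{proof}

\begin{lemm}\label{lemm:sobolev}
\begin{enumerate}[$(1)$]
\item
$N(g-\langle g\rangle)\lesssim\|\nabla g\|$ and $N(g)+\|g\|_{L_6}+|h^{1/8}g|_2\lesssim\|g\|_{H^1}$.
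If $\int_\BT g(r,z)\,dz=0$ for $r>1/2$, then $\|g\|\lesssim\|\nabla g\|$.
\item
For $\Bu=U\Be_r+V\Be_z\in H^1$, one has
$\int U(h,z)^2dz\le\|\BD\Bu\|^2$ and $\|\nabla\Bu\|\lesssim\|\BD\Bu\|$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1). Set $G(y,z)=g((y^2+h^2)^{1/2},z)$ and regard $y$ as the radial variable of $\BR^2\times\BT$.
This substitution preserves the measure, $\|\nabla G\|\le2\|\nabla g\|$, and $dr\le dy$.
Moreover,
$$
\int_\BT\int_0^\infty\chi(y)G^4\,dy\,dz=-\int_\BT\int_0^\infty y\,\pd_y(\chi G^4)\,dy\,dz\lesssim\|G\|_{H^1(\{y<2\})}^4
$$
by the embedding $H^1\subset L_6$.
The assertions other than the one for $h^{1/8}g$ now follow from the Sobolev and Poincar\'e inequalities on fixed domains,
and from Poincar\'e's inequality in $z$.
For $h^{1/8}g$, use $|g(h,z)-g(r,z)|^2\le\log(1/h)\int_h^1g_r^2\,r\,dr$ and average over $1/2<r<1$.

(2). Both $U_r$ and $U/r$ are entries of $\BD\Bu$, and $-\pd_r(U^2)\le r(U_r^2+U^2/r^2)$. This gives the first inequality.
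The periodically extended meridian domain is covered, with bounded overlap,
by uniformly Lipschitz boxes $Q$ on which $r$ is comparable with the diameter of $Q$.
A planar rigid motion with $U=0$ is a translation.
Hence the planar Korn inequality bounds $\nabla(U,V)$ in $L_2(Q)$ by its symmetric part and $U/r$.
Summation gives the second inequality.
\end{proof}

We next consider the form
$$
\langle F,G\rangle=\iint\frac{\nabla F\cdot\nabla G}{r},\quad \en{G}=\langle G,G\rangle^{1/2}.
$$
If $\|\nabla F\|$ and $\en G$ are finite, integration by parts gives
\begin{equation}\label{jacobian}
\int FG_s\,ds=\iint(F_zG_r-F_rG_z),\qquad \|\nabla(G/r)\|\lesssim\en G+|G/h|_2.
\end{equation}
There is no term at infinity in the first formula, because $|\int FG_z\,dz|\le\|F_z\|_0\|G_z\|_0$ is integrable for large $r$.
The second formula is Hardy's inequality.

For a smooth function $g$ on the meridian, $g^*$ denotes the extension of $g$ which minimizes $\en\cdot$.
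It solves $\vph_{rr}-\vph_r/r+\vph_{zz}=0$.
By separation of variables, the gradient of any solution with $\en\vph<\infty$ decays exponentially as $r\to\infty$.
Such a solution is therefore determined by its trace, and
\begin{equation}\label{green}
\langle g^*,G\rangle=-\int\frac Gh\,\pd_\Bn g^*\,ds\quad\text{whenever $\en G<\infty$.}
\end{equation}

\begin{lemm}\label{lemm:rellich}
There hold the estimates
$$
|\pd_\Bn g^*|_2\le(1+C\delta)|g_s|_2,\qquad \en{g^*}^2\lesssim\iint\frac{(g^*_r)^2}{r}+|g/h|_2^2.
$$
\end{lemm}

\begin{proof}
The function $\vph=g^*$ satisfies the Rellich identity
$$
\pd_r(\vph_r^2-\vph_z^2)+2\pd_z(\vph_r\vph_z)=2\vph_r^2/r.
$$
Integrating it and using $g_z=\vph_z+\eta\vph_r$ on the meridian, we have
$$
\int(1+\eta^2)\vph_r^2\,dz+2\iint\vph_r^2/r=\int g_z^2\,dz.
$$
This implies the first estimate.
Multiplying the identity by $1-h/r$ before integrating gives
$\iint hr^{-2}\vph_z^2\le3\iint\vph_r^2/r+\delta\en\vph^2$. On the other hand, by minimality,
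$$
\en\vph^2\le\en{\chi(r/h)\vph}^2\lesssim\iint_{r<2h}\frac{|\nabla\vph|^2}{r}+|g/h|_2^2.
$$
The second estimate follows when $\delta$ is small, which we assume from now on.
\end{proof}

Finally, we introduce the field of a line of sources on the axis:
$$
\zeta^0(r,z)=-\int_\BR\frac{r^2\eta(z-x)}{2(r^2+x^2)^{3/2}}\,dx,\quad
W^0(r,z)=-\int_r^\infty\zeta^0_z(y,z)\,\frac{dy}{y}.
$$
Both functions have zero mean in $z$, and $W^0_r=\zeta^0_z/r$, $W^0_z=-\zeta^0_r/r$.

\begin{lemm}\label{lemm:line}
One has $|\zeta^0|+r|W^0|\lesssim1$, $\en{\zeta^0}^2\lesssim|\kappa|_2^2\log(1/m)$, and
$$
N(W^0)+|(\zeta^0+\eta)/h|_2+\en{\zeta^0+\eta^*}\lesssim|\kappa|_2.
$$
\end{lemm}

\begin{proof}
The kernel $k_r(x)=r^2(r^2+x^2)^{-3/2}/2$ has integral one, and $\pd_rk_r=-\pd_x(xk_r/r)$.
Thus $|\zeta^0|+r|\zeta^0_z|\lesssim\delta$, which gives the first assertion.
Also, $\nabla\zeta^0$ is the convolution of $\eta_z$ with kernels dominated by the Poisson kernel,
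whose Fourier transforms are $O(e^{-r|\xi|/2})$.
Let $\CM$ be the Hardy-Littlewood maximal function of $\eta_z$, so that $\|\CM\|_0\lesssim|\kappa|_2$. Then
$$
|\nabla\zeta^0|\lesssim\min(\CM,\,r^{-1/2}|\kappa|_2),\quad |\zeta^0+\eta|\lesssim r\CM,\quad
|W^0|^4\lesssim r^{-1}\CM^2|\kappa|_2^2.
$$
The last bound follows from the geometric mean of the two bounds for $\nabla\zeta^0$.
Integrating these inequalities proves the assertions, since $\zeta^0+\eta^*$ is the minimal extension of its trace
and hence $\en{\zeta^0+\eta^*}\le\en{\chi(r/h)(\zeta^0+\eta)}$.
\end{proof}

\section{Estimates of the curvature}\label{sec:curv}
Let $(\Bu,p,h)$ be a solution of \eqref{NS}, considered at a time $t>0$. With $D_t=\pd_t+\Bu\cdot\nabla$, we set
$$
\Bf=\varrho D_t\Bu,\quad \omega=U_z-V_r,\quad \Phi=r\omega,\quad \zeta=rU_z,\quad W=V_z,\quad q=p+2P
$$
in $\Omega_t$, and on the meridian
$$
a=U,\quad b=V,\quad e=\Bu_s\cdot\Bt,\quad \alpha=\frac{a+\cos\theta}{h},\quad \ta=\alpha-P.
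$$
The dissipation is measured by
$$
Y=|\kappa|_2^2+|\omega|_2^2+\en\Phi^2+\|\Bf\|^2+\CE/\vps.
$$
The aim of this section is to prove

\begin{theo}\label{theo:curv}
There is $\delta_0(M)>0$ such that, if Assumption $\ref{assu:thin}$ holds with $\delta\le\delta_0$, then
$$
\frac{d\CE}{dt}+\frac YC\le C\Big(\|\Bf\|^2+\frac\CE\vps\Big),\qquad
\frac{dJ}{dt}\lesssim Y,\qquad |a+\cos\theta-Ph|\lesssim(hY)^{1/2}.
$$
\end{theo}

\subsection{Identities}
The equations in $\Omega_t$ give
\begin{equation}\label{bulk}
\nabla p=\frac{\Phi_z\Be_r-\Phi_r\Be_z}{r}-\Bf,\quad W_r=\frac{\zeta_z-\Phi_z}{r},\quad W_z=-\frac{\zeta_r}{r}.
\end{equation}
By \eqref{jacobian}, we have for $\en G<\infty$
\begin{equation}\label{pairing}
\Big|\int pG_s\,ds+\langle\Phi,G\rangle\Big|\le\|\Bf\|\,\en G,\quad
\int WG_s\,ds=-\langle\zeta,G\rangle+\iint\frac{\Phi_zG_z}{r}.
\end{equation}

The tangential stress vanishes on $\Gamma_t$.
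Hence $\BD\Bu$ has there the eigenvalues $e$, $a/h$, and $-e-a/h$ in the meridional, azimuthal, and normal directions.
The two components of the stress condition become
\begin{equation}\label{stress}
\omega=2\Bu_s\cdot\Bn,\quad \kappa=p/2+\alpha+e=q/2+\ta+e.
\end{equation}
The first relation is classical (cf. \cite{LH}),
and the combination $\Bu+\Bn$ behind $\alpha$ is familiar from planar Stokes flow (cf. \cite{Ho}).
Following the particles of the meridian, we obtain
\begin{equation}\label{kinematic}
D_th=a,\quad D_t\theta=\omega/2,\quad D_t(ds)=e\,ds,\quad D_t\kappa=\omega_s/2-e\kappa.
\end{equation}
Since $\Bu_s=e\Bt+(\omega/2)\Bn$ and $h_s=\sin\theta$, it follows from \eqref{stress} that
\begin{equation}\label{alphas}
h\alpha_s=\frac\omega2\cos\theta-\Big(\frac p2+2\alpha\Big)\sin\theta,\quad b_s=e\cos\theta-\frac\omega2\sin\theta.
\end{equation}
Rotating $\BD\Bu$ back to the basis $\Be_r,\Be_z$ gives
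$$
W=e\cos2\theta-\frac ah\sin^2\theta,\quad U_z=\frac\omega2+\Big(e+\frac a{2h}\Big)\sin2\theta
$$
on the meridian. We rewrite these relations as
\begin{gather}
e=\frac{W}{\cos^2\theta}+\eta^2\Big(\kappa-\frac p2-\frac{\cos\theta}h\Big)
=W+k_2(\theta)\Big(2W+\alpha-\frac{\cos\theta}h\Big),\label{eW}\\
\zeta=\Phi/2-\eta+hk_1(\theta)(2W+\alpha)+k_3(\theta),\label{zeta}
\end{gather}
where $k_1=\frac12\tan2\theta$, $k_2=\sin^2\theta/\cos2\theta$, and $k_3=\tan\theta-k_1\cos\theta=O(\theta^3)$.
In $\Omega_t$ we define
\begin{gather*}
G_j=\chi(r/h)k_j(\theta)(2W+\alpha)\quad(j=1,2),\qquad G_3=hG_1+\chi(r/h)k_3(\theta),\\
\zeta^1=\zeta-\Phi/2+\eta^*-G_3.
\end{gather*}
By \eqref{zeta}, $\zeta^1$ vanishes on the meridian.
Taking $G=\zeta^1$ in \eqref{green} and \eqref{pairing} therefore yields
\begin{equation}\label{zeta1}
\en{\zeta^1}\le2\en\Phi+\en{G_3},\quad |\langle\Phi,\zeta^1\rangle|\le\|\Bf\|\,\en{\zeta^1}.
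\end{equation}

\subsection{Auxiliary estimates}
\begin{lemm}\label{lemm:aux}
Let $\delta$ be small and $\Sigma=(\delta Y+\CE/\vps)^{1/2}$. Then
\begin{gather}
|\theta p|_2+|\theta\alpha|_2+|\theta e|_2+|h\kappa\alpha|_2+\|\nabla G_2\|+\en{G_3}\lesssim\Sigma,\label{aux1}\\
\sup h^{1/2}|\ta|+|\ta|_4+|e|_4+|\kappa|_4\lesssim Y^{1/2},\label{aux2}\\
\|\nabla\omega\|+\|U_z-\zeta^0/r\|_{H^1}+\|W-W^0\|_{H^1}\lesssim Y^{1/2}.\label{aux3}
\end{gather}
\end{lemm}

\begin{proof}
We first work with $Y_1=Y+N(W)^2$ and $\Sigma_1=(\delta Y_1+\CE/\vps)^{1/2}$, which are finite.

{\bf Step 1}: the pressure.
Since $P\lesssim1/h$, the first formula of \eqref{eW} and \eqref{stress} give
\begin{equation}\label{pointwise}
|e|\lesssim|W|+\theta^2(|\kappa|+|q|)+\theta^2/h,\quad |\ta|\lesssim|W|+|q|+|\kappa|+\theta^2/h.
\end{equation}
By \eqref{bulk} and Lemma \ref{lemm:sobolev}, $N(q-\langle q\rangle)\lesssim Y^{1/2}$.
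To bound $\langle q\rangle$, we use the conservation of volume and the definition of $P$:
$$
0=\int h(a-\eta b)\,dz=\int\big(h^2\ta+h(1-\cos\theta)\big)\,dz+\frac12\int h^2b_s\,ds.
$$
Inserting $\ta=\kappa-q/2-e$, \eqref{alphas}, and \eqref{pointwise}, and absorbing a term $C\delta^2\vps^2|\langle q\rangle|$, we find
$$
\vps^2|\langle q\rangle|\lesssim\int h^2\big(|q-\langle q\rangle|+|W|+|\kappa|+|\omega|+\theta^2/h\big)\,ds.
$$
Now $\int h^2|g|\,ds\lesssim\vps^{7/4}\min(|g|_2,|g|_4)$. Hence $\vps^{1/4}|\langle q\rangle|\lesssim Y_1^{1/2}$, and $N(q)\lesssim Y_1^{1/2}$.

{\bf Step 2}: the terms containing $\theta$.
Lemma \ref{lemm:N}, \eqref{bernis}, \eqref{pointwise}, and $|P\theta|_2^2\le\CE/\vps$ show that
$$
|\theta W|_2+|\theta p|_2+|\theta\alpha|_2+|\theta e|_2\lesssim\Sigma_1.
$$
Thus $|h\alpha_s|_2^2\lesssim Y_1$ by \eqref{alphas}.
On an arc $I$ of length comparable with $h$, one has $\int_Ig^2ds\lesssim|g|_4^2$. Therefore, by \eqref{pointwise},
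$$
\sup_Ih\ta^2\lesssim\int_I(\ta^2+h^2\alpha_s^2)\,ds\lesssim Y_1.
$$
This implies $|h\kappa\alpha|_2^2\lesssim EY_1+E/\vps\lesssim\Sigma_1^2$. For $j=1,2$,
$$
|\nabla G_j|+|G_j|/h\lesssim(|\theta|/h+|\kappa|)(|W|+|\alpha|)+\delta(|\nabla W|+|\alpha_s|).
$$
We square this, multiply by $h$, integrate over $\{r<2h\}$, and use Lemma \ref{lemm:N} for $W$.
Since $\en{\chi(r/h)k_3}\lesssim\delta|\kappa|_2$ by \eqref{bernis}, we obtain \eqref{aux1} with $\Sigma_1$ in place of $\Sigma$.

{\bf Step 3}: $Y_1\lesssim Y$.
By \eqref{zeta1} and Lemma \ref{lemm:line}, $\en{\zeta-\zeta^0}\lesssim Y^{1/2}+\Sigma_1$.
By \eqref{bulk}, the same bound holds for $\|\nabla(W-W^0)\|$.
The function $W-W^0$ has zero mean in $z$ for $r>1/2$, so that Lemmas \ref{lemm:sobolev} and \ref{lemm:line} give
$$
N(W)^2\lesssim Y+\delta N(W)^2.
$$
Hence $Y_1\lesssim Y$ for small $\delta$.
This proves \eqref{aux1}, the bound for $\sup h^{1/2}|\ta|$, and the last bound in \eqref{aux3}.
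The other two bounds in \eqref{aux3} follow from Lemma \ref{lemm:sobolev} and the second formula of \eqref{jacobian},
applied to $\Phi$ and $\zeta-\zeta^0$.
Indeed, $|(\zeta-\zeta^0)/h|_2\lesssim Y^{1/2}$ by \eqref{zeta} and Lemma \ref{lemm:line}.

{\bf Step 4}: the fourth powers. By \eqref{pointwise},
$$
|\ta|_4^4\lesssim\int h\ta^2\big(W^2+q^2+\kappa^2+\theta^4/h^2\big)\,ds\lesssim|\ta|_4^2\,Y+Y^2.
$$
The second formula of \eqref{eW} gives $|e|\lesssim|W|+|\ta|+\theta^2/h$, and $\kappa=q/2+\ta+e$.
Together with \eqref{bernis}, this completes the proof of \eqref{aux2}.
\end{proof}

\subsection{Proof of Theorem \ref{theo:curv}}
By \eqref{kinematic}, $dE/dt=\int((a-he)\kappa^2+h\kappa\omega_s)\,ds$.
Using $h\omega_s=\Phi_s-\omega\sin\theta$ and \eqref{stress}, we write
$$
\frac{dE}{dt}=-\int\kappa^2\cos\theta\,ds+I_1+I_2+I_3+I_4,
$$
where
\begin{alignat*}{2}
I_1&=\int\big(h(\alpha-e)\kappa^2-\kappa\omega\sin\theta\big)\,ds,\quad& I_2&=\int\alpha\Phi_s\,ds,\\
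I_3&=\int(e-W)\Phi_s\,ds,& I_4&=\int(p/2+W)\Phi_s\,ds.
\end{alignat*}
Lemma \ref{lemm:aux} gives
$$
|I_1|\le|h\kappa\alpha|_2|\kappa|_2+E^{1/2}|e|_4|\kappa|_4+\delta|\kappa|_2|\omega|_2\lesssim\Sigma Y^{1/2}.
$$
By \eqref{alphas} and \eqref{aux1},
$$
I_2=-\int\omega h\alpha_s\,ds=-\frac12\int\omega^2\cos\theta\,ds+O(\Sigma Y^{1/2}).
$$
By \eqref{eW}, \eqref{jacobian}, and \eqref{bernis},
\begin{align*}
|I_3|&=\Big|\int G_2\Phi_s\,ds+\int h\omega\Big(\frac{k_2\cos\theta}{h}\Big)_sds\Big|\\
&\lesssim\|\nabla G_2\|\,\en\Phi+\delta|\omega|_2|\kappa|_2\lesssim\Sigma Y^{1/2}.
\end{align*}
For $I_4$, we take $G=\Phi$ in \eqref{pairing} and insert $\zeta=\Phi/2-\eta^*+G_3+\zeta^1$. By \eqref{zeta1},
$$
I_4=-\iint\frac{\Phi_r^2}{r}+\langle\eta^*,\Phi\rangle+O\big((\Sigma+\|\Bf\|)Y^{1/2}\big).
$$
Moreover, $|\langle\eta^*,\Phi\rangle|\le(1+C\delta)|\kappa|_2|\omega|_2$ by \eqref{green} and Lemma \ref{lemm:rellich}.
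Altogether,
\begin{equation}\label{key}
\frac{dE}{dt}+|\kappa|_2^2-|\kappa|_2|\omega|_2+\frac12|\omega|_2^2+\iint\frac{\Phi_r^2}{r}\le C(\Sigma+\|\Bf\|)Y^{1/2}.
\end{equation}
The decisive point is that $x^2-xy+y^2/2\ge(x^2+y^2)/6$.

Taking $G=\Phi-\Phi^*$ in \eqref{green} and \eqref{pairing} gives $\en{\Phi-\Phi^*}\le\|\Bf\|$.
Hence, by Lemma \ref{lemm:rellich},
$$
\en\Phi^2\lesssim\iint\Phi_r^2/r+|\omega|_2^2+\|\Bf\|^2.
$$
In addition, by \eqref{kinematic} and \eqref{aux1},
$$
\frac1\vps\frac d{dt}\int\theta^2\,ds=\frac1\vps\int(\theta\omega+\theta^2e)\,ds\lesssim(Y\CE/\vps)^{1/2}.
$$
Combining these with \eqref{key}, Young's inequality, and the smallness of $\delta$, we obtain the first assertion.
The second follows from \eqref{bernis}, \eqref{aux1}, and
$$
\frac{dJ}{dt}=\int\frac{\theta^2}{h}\Big(2\theta\omega+\theta^2(e-\alpha)+\frac{\theta^2\cos\theta}{h}\Big)\,ds.
$$
The third is contained in \eqref{aux2}. This completes the proof of Theorem \ref{theo:curv}.

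\section{Estimates of the acceleration}\label{sec:acc}
In this section $\varrho\le K$, and the constants may also depend on $K$.
Let $u_n=\Bu\cdot\Bn$, so that $u_n\,ds=h_t\,dz$. We set $B=1+\|\Bu\|_{H^1}$ and
$$
\CF=\|\BD\Bu\|^2+2\int hHu_n\,ds+1-\frac{\bar h^2}{\vps^2}.
$$

\begin{theo}\label{theo:acc}
Under the assumptions of Theorem $\ref{theo:curv}$,
\begin{gather}
\CF\ge\|\BD\Bu\|^2-CB,\qquad \CF\ge-C\vps^{1/8}B,\label{Flow}\\
\frac{d\CF}{dt}+\frac{\|\Bf\|^2}{2\varrho}\le CB^4\big(\vps^{1/8}Y+m^{-2/3}\big).\label{Fder}
\end{gather}
\end{theo}

\begin{proof}
By Lemmas \ref{lemm:N} and \ref{lemm:sobolev}, and by $\CE\le1$,
\begin{equation}\label{traces}
|u_n|_2+|\Bu|_4+\delta^{-1/2}|\eta b|_2\lesssim\|\Bu\|_{H^1},\qquad |\theta|_2+|hH-1|_2\lesssim\vps^{1/2}.
\end{equation}

{\bf Step 1}: the lower bounds.
The first one follows from \eqref{traces}.
For the second, note that $\int(Ph-1)^2dz=1-\bar h^2/\vps^2$. Lemma \ref{lemm:sobolev} (2) thus gives
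$$
\|\BD\Bu\|^2+1-\frac{\bar h^2}{\vps^2}\ge2\int a(Ph-1)\,dz=-2\int u_n\,ds+2\int\eta b(Ph-1)\,dz.
$$
Since $\int\eta^2h^{-1/4}dz=-\frac43\int h^{3/4}\eta_z\,dz\lesssim\vps^{1/4}$, we have
$\int|\eta b|\,dz\lesssim\vps^{1/8}|h^{1/8}b|_2\lesssim\vps^{1/8}B$.
Together with \eqref{traces}, this proves \eqref{Flow}.

{\bf Step 2}: an identity.
Multiplying \eqref{NS} by $\Bu_t$ gives
$$
\iint r\big(\Bf\cdot\Bu_t+2\BD\Bu:\BD\Bu_t\big)+2\int hH\,\Bu_t\cdot\Bn\,ds=0.
$$
Let $rU=-\Psi_z$ and $rV=\Psi_r$. Differentiating $hh_t=-\frac d{dz}\Psi(h,z,t)$ in time yields
$$
(hh_t)_t=h\Bu_t\cdot(\Be_r-\eta\Be_z)-(hh_tb)_z.
$$
By this formula and the transport theorem,
$$
\iint r\,\Bf\cdot\Bu_t+\frac d{dt}\Big(\|\BD\Bu\|^2+2\int hHu_n\,ds\Big)=\int hu_n\big(2D_tH-|\BD\Bu|^2\big)\,ds=:\mathcal R.
$$
It follows from \eqref{kinematic} that $h(2D_tH-|\BD\Bu|^2)=-\Phi_s+2he(\kappa-e)-2a(\alpha+e)$.
Since $(u_n)_s=\omega/2-\kappa\,\Bu\cdot\Bt$, we obtain
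$$
\mathcal R=\int h\Big(\frac{\omega^2}2-\omega\kappa\,\Bu\cdot\Bt+2u_ne(\kappa-e)\Big)ds-2\int u_na(\alpha+e)\,ds.
$$
The first integral is $O(\vps^{1/4}BY)$ by \eqref{aux2}, \eqref{traces}, and H\"older's inequality. In the second,
$$
a(\alpha+e)=P(Ph-\cos\theta)+O\big(|\ta|+|e|+h\ta^2+he^2\big).
$$
We use $|g|_2\lesssim m^{-1/4}|g|_4$, $\int hu_n\,ds=0$, and $2P\int u_n\,ds=\frac d{dt}(\bar h^2/\vps^2)$. The result is
$$
\mathcal R=\frac d{dt}\frac{\bar h^2}{\vps^2}+O\big(B(\vps^{1/4}Y+m^{-1/4}Y^{1/2}+\vps^{-1/2})\big).
$$
As $m\le\vps$, the error is bounded by the right side of \eqref{Fder}.

{\bf Step 3}: the convection term.
We claim that $|\nabla\Bu|\le C/r+g$ with $\|g\|_{L_6}\lesssim Y^{1/2}+B$.
For the entries $U_z$, $W$, and $V_r=U_z-\omega$, this follows from \eqref{aux3} and Lemmas \ref{lemm:sobolev} and \ref{lemm:line}.
The remaining entries are $U/r$ and $U_r=-U/r-W$, and
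$$
\frac Ur=\frac{h(Ph-\cos\theta)}{r^2}+\frac{h^2\ta}{r^2}-\frac1{r^2}\int_h^ryW(y,z)\,dy.
$$
The first term is $O(1/r)$. The sixth power of the $L_6$ norm of the second is $O(\int h^2\ta^6dz)=O(Y^3)$.
The third is treated by Hardy's inequality. This proves the claim.

Distinguishing the cases $|\nabla\Bu|\le2C/r$ and $|\nabla\Bu|\le2g$, we get
$$
\|\nabla\Bu\|_{L_3}^3\lesssim m^{-1}+B^{3/2}\|g\|_{L_6}^{3/2}.
$$
Therefore $\|\Bu\cdot\nabla\Bu\|^2\le\|\Bu\|_{L_6}^2\|\nabla\Bu\|_{L_3}^2\lesssim B^4(m^{-2/3}+Y^{1/2})$.
Since
$$
\iint r\,\Bf\cdot\Bu_t\ge\frac{\|\Bf\|^2}{2\varrho}-\frac\varrho2\|\Bu\cdot\nabla\Bu\|^2,
$$
Step 2 now gives \eqref{Fder}.
\end{proof}

\section{Solutions issuing from the cylinder}\label{sec:cyl}
An abstract instability theorem would follow the solution only up to an amplitude depending on $\vps$ and $\varrho$,
which is not enough for \eqref{hyp}. In this section we prove

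\begin{theo}\label{theo:cyl}
There are absolute constants $c_1>0$ and $K_1\ge3$ such that, for $0<\vps\le\varrho\le c_1$,
the system \eqref{NS} has a smooth solution on $(-\infty,0]$ which satisfies Theorem $\ref{theo:main}$ $(1)$ and, at $t=0$,
$$
\|h\|_0=\vps,\quad \|h\|_2\le K_1\vps,\quad \|h-\bar h\|_0\ge\vps/K_1,\quad \|\Bu\|_{H^1}\le K_1.
$$
Its value at $t=0$ satisfies Assumption $\ref{assu:data}$.
\end{theo}

We expand the solution in powers of the unstable exponential, as in the parameterization method for invariant manifolds (cf. \cite{CFL}).
Divide lengths and time by $\vps$.
Then the cylinder has radius $1$, the basic wave number is $\beta=2\pi\vps$,
and $\varrho$ is replaced by $\tr=\vps\varrho\in[\vps^2,\vps]$. All constants in this section are absolute.

\subsection{The linear problem}
For integers $n\ge1$ and $|k|\le n$, let $X_{nk}$ be the space of $\vph=(\vph_1,\vph_2)(y)$
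such that $(\vph_1\Be_r+\vph_2\Be_z)e^{ik\beta z}$ is a solenoidal $H^1$ field on $\{y>1\}$, where $y$ is the radial variable.
The symbols $\nabla\vph$ and $\BD\vph$ refer to this field, and $\|\cdot\|$ and $(\cdot,\cdot)$ now refer to $L_2((1,\infty),y\,dy)$.
We set
$$
\|\vph\|_{nk}^2=\tr n\|\vph\|^2+\|\nabla\vph\|^2.
$$
By Lemma \ref{lemm:sobolev} (2) and $\sup|\vph|^2\le2\|\vph\|\|\vph_y\|$,
\begin{equation}\label{modes}
\begin{gathered}
|\vph_1(1)|\le\|\BD\vph\|,\quad \|\nabla\vph\|\lesssim\|\BD\vph\|,\\
(1+\beta|k|)^{1/2}|\vph_1(1)|+\tr^{1/4}\sup|\vph|\lesssim\|\vph\|_{nk}.
\end{gathered}
\end{equation}
The linearized problem for the time dependence $e^{n\lambda t}$ corresponds to the form
$$
\mathfrak a_{nk}(\Bv,\vph)=\tr n\lambda(\Bv,\vph)+2(\BD\Bv,\BD\vph)+\frac{2(\beta^2k^2-1)}{n\lambda}v_1(1)\overline{\vph_1(1)}.
$$

\begin{lemm}\label{lemm:eigen}
For small $\vps$, there are $\lambda\in(3/4,1)$ and $\phi\in X_{11}$ such that
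$\phi_1(1)=1$, $\|\phi\|_{11}\lesssim1$, and $\mathfrak a_{11}(\phi,\cdot)=0$.
For $n\ge2$, the forms $\mathfrak a_{nk}$ are bounded and coercive on $X_{nk}$ with absolute constants.
\end{lemm}

\begin{proof}
Let $g(\lambda)$ be the minimum of $\tr\lambda\|\vph\|^2+2\|\BD\vph\|^2$ over $\vph\in X_{11}$ with $\vph_1(1)=1$.
It is concave, hence continuous, and $g\ge2$ by \eqref{modes}.
The choice $\vph=y^{-1}(\chi(\vps y),\frac{i}{2\pi}\chi'(\vps y))$ shows that $g(\lambda)\le2+C\vps\log(1/\vps)$ for $\lambda\le1$.
Thus $g(\lambda)=2(1-\beta^2)/\lambda$ for some $\lambda\in(3/4,1)$, and the minimizer is the required $\phi$.
For $n\ge2$ we have $n\lambda\ge3/2$, so that the last assertion follows from \eqref{modes}.
\end{proof}

\subsection{Proof of Theorem \ref{theo:cyl}}
We consider real series
$$
\Bv=\sum_{n\ge1}\sum_{|k|\le n}\Bv_{nk}(y)e^{n\lambda t+ik\beta z},\quad \nu=\|\Bv\|_X:=\sum\|\Bv_{nk}\|_{nk}\ll1,
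$$
for $t<0$. Let $A_{nk}=(\Bv_{nk})_1(1)/(n\lambda)$. Note that $A_{n0}=0$, because $1/y\notin L_2(y\,dy)$. We set
$$
A=\sum A_{nk}e^{-\beta|k|(y-1)}e^{n\lambda t+ik\beta z},\quad r=(y^2+2A)^{1/2},\quad h=r|_{y=1}.
$$
Then $r\,dr=jy\,dy$ with $j=1+A_y/y$.
As in \cite{Be}, solenoidal fields are transported by the Piola transform $\mathcal P\Bv=U\Be_r+V\Be_z$, where
$$
V=v_2/j,\quad U=(yv_1+A_zV)/r.
$$
For $\Bu=\mathcal P\Bv$, the kinematic condition reads $A_t=v_1$ at $y=1$, which holds by construction.
The other equations of \eqref{NS} amount to
\begin{equation}\label{weak}
\iint r\big(\tr D_t\Bu\cdot\mathcal P\vph+2\BD\Bu:\BD\mathcal P\vph\big)+2\int H\vph_1(1,z)\,dz=0
\end{equation}
for all solenoidal $\vph$.
We test with the conjugate of a mode $\vph(y)e^{ik\beta z}$, average in $z$, and take the coefficient of $e^{n\lambda t}$.
This coefficient vanishes unless $n\ge1$ and $|k|\le n$.
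Since $H=1-A-A_{zz}$ up to quadratic terms, \eqref{weak} becomes
\begin{equation}\label{coeff}
\mathfrak a_{nk}(\Bv_{nk},\vph)+Q_{nk}(\Bv;\vph)=0\quad\text{for all $\vph\in X_{nk}$.}
\end{equation}
Here $Q_{nk}$ is at least quadratic in $\Bv$, so that $Q_{1k}=0$. We claim that
\begin{equation}\label{Q}
\sum_{n,k}\ \sup_{\|\vph\|_{nk}\le1}|Q_{nk}(\Bv;\vph)|\lesssim\nu^2.
\end{equation}

For a series $g$, let $[g]_\infty=\sum\sup|g_{nk}|$ and $[g]_2=\sum\|g_{nk}\|$.
The first is an algebra norm, and $[gg']_2\le[g]_\infty[g']_2$. Let $\pd$ stand for $\pd_y$ or $\pd_z$.
From \eqref{modes}, $|k|\le n$, and $\|y^{-1}e^{-\beta|k|(y-1)}\|^2\le(\beta|k|)^{-1}$, we have
\begin{gather*}
[A]_\infty+[A_t]_\infty+[\pd A_t/y]_2+[\nabla\Bv]_2+\tr^{1/4}[\Bv]_\infty\lesssim\nu,\\
[\pd A]_\infty+[\pd^2A/y]_2\lesssim\vps\nu.
\end{gather*}
Put $\Xi=(A/y^2,\pd A/y)$, and let $\sa$ denote various analytic functions of $\Xi$ with $\sa(0)=0$, so that $[\sa]_\infty\lesssim\nu$.
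Since $\vph_1/y$ is an entry of $\nabla\vph$, the chain rule gives
$$
\mathcal P\vph=\vph+\sa\vph,\quad \nabla\mathcal P\vph=\nabla\vph+\sa\nabla\vph+\sbb\vph,
$$
where $\sbb$ is linear in $(\pd^2A/y,\pd A/y^2)$ with coefficients analytic in $\Xi$.
Thus $[\sbb]_2\lesssim\vps\nu$.
As $\vps\tr^{-1/4}\le1$, the viscous term satisfies \eqref{Q}. Next,
$$
D_t\Bu=\Bv_t+\sa\Bv_t+\Big(\sa_t\Bv-\frac{A_t}{jy}\pd_y\Bu+\Bu\cdot\nabla\Bu\Big).
$$
The bracket has $[\,\cdot\,]_2\lesssim\tr^{-1/4}\nu^2$, and $\tr\|\vph\|\le\tr^{1/2}\|\vph\|_{nk}$.
For the term $\sa\Bv_t$ we use $\tr n'\|\Bv_{n'k'}\|\|\vph\|\le\|\Bv_{n'k'}\|_{n'k'}\|\vph\|_{nk}$, which holds for $n'\le n$.
Finally, the nonlinear part of $H$ has the form $g_0(A,A_z)+\pd_zg_1(A,A_z)$, where $g_0$ and $g_1$ are analytic and at least quadratic.
The weight $(1+\beta|k|)^{1/2}$ is submultiplicative, and $\sum(1+\beta|k|)^{3/2}|A_{nk}|\lesssim\nu$.
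Together with \eqref{modes}, this proves \eqref{Q}.
The same estimates show that $Q$ has Lipschitz constant $O(\nu)$ on the ball of radius $\nu$.

Now write $\Bv=\vartheta\,\Re(\phi e^{\lambda t+i\beta z})+\Bw$, where $\Bw$ contains only terms with $n\ge2$.
The equations \eqref{coeff} with $n=1$ hold by Lemma \ref{lemm:eigen}.
If $\vartheta$ is a small absolute constant, the Lax-Milgram lemma and the contraction principle solve the others,
with $\|\Bw\|_X\lesssim\vartheta^2$.

For $t<0$, the factor $e^{n\lambda t}$ shows that $A$ is smooth and that all derivatives of $\Bv$ in $z$ and $t$ belong to $H^1$.
These quantities are $O(e^{\lambda t})$ as $t\to-\infty$.
By \eqref{weak} and the regularity theory of the stationary Stokes problem, $\Bu$ is a smooth solution of \eqref{NS} with $\Bu\in H^2$ and $\nabla p\in L_2$.
At $t=-1$, we have $\sum k^2e^{-n\lambda}|A_{nk}|\lesssim1$, $\|\nabla\Bu\|\lesssim1$, and $\vps\|\Bu\|\lesssim\vps\tr^{-1/2}\le1$.
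In the original variables, therefore,
$$
h/\vps=1+\vartheta\lambda^{-1}e^{-\lambda}\cos2\pi z+O(\vartheta^2),\quad \|h\|_2\lesssim\vps,\quad \|\Bu\|_{H^1}\lesssim1
$$
at that time. A translation in time completes the proof of Theorem \ref{theo:cyl}.

\section{Proof of Theorems \ref{theo:main} and \ref{theo:main2}}\label{sec:proof}
Suppose that the assumptions of Theorem \ref{theo:main2} hold. We set
$$
\tau_0=1+\arsinh K,\quad M=4Ke^{\tau_0}.
$$
From now on the constants depend only on $K$.
We choose first a large number $M_1=M_1(K)$, then $\delta\le\min(\delta_0,\gamma)$ small, and finally $c$ small.

\subsection{A priori bounds}
At $t=0$ we have $\max h\le2K\vps$ and $\sup|\eta|+\CE+J\lesssim\vps$.
The field $\Bu^\flat$ has the boundary values $a=Ph_0-1$ and $b=0$, so that
$\int a^2dz=-\int a\,dz=1-\bar h_0^2/\vps^2$.
Since $\int\eta^2\log(1/h_0)\,dz\lesssim\int\eta^2h_0^{-1/4}dz\lesssim\vps$, direct integration shows that
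both $\|\BD\Bu^\flat\|^2$ and $\|\Bu^\flat\|_{H^1}^2$ equal $\int a^2dz+O(\vps)$.
Hence $\|\Bu^\flat\|_{H^1}\le2$, and the value of $\CF$ at $(\Bu^\flat,h_0)$ is $O(\vps)$. By \eqref{traces},
\begin{equation}\label{F0}
\CF(0)\lesssim\|\Bu_0-\Bu^\flat\|_{H^1}+\vps.
\end{equation}

Let $[0,T_1)$ be the largest subinterval of $[0,\min(T,\tau_0\vps))$ on which
\begin{equation}\label{boot}
|\eta|\le\delta,\quad \CE\le\delta^3,\quad h\le M\vps,\quad B\le M_1,\quad \int_0^tY\,dt'\le1.
\end{equation}
It is nonempty by continuity.
At an extremum of $h(t)$ one has $\theta=0$ and $h_t=a$. Thus Theorem \ref{theo:curv} gives, for almost every $t<T_1$,
\begin{equation}\label{neck}
m'=-1+Pm+O\big((mY)^{1/2}\big),
\end{equation}
and the same equation holds for $\max h$. It follows that
$$
3(m^{1/3})'\le-\frac12m^{-2/3}+C\vps^{1/3}(\vps^{-1}+Y),\quad\text{hence}\quad \int_0^{T_1}m^{-2/3}dt\lesssim\vps^{1/3}.
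$$
Integrating \eqref{Fder}, we obtain
\begin{equation}\label{Fint}
\CF(t)+\frac1{2\varrho}\int_0^t\|\Bf\|^2dt'\le\CF(0)+CM_1^4\vps^{1/8}.
\end{equation}

The energy $\frac\varrho2\|\Bu\|^2+2\int h\,ds$ is nonincreasing and $\vps\le\varrho$, so that $\|\Bu\|\lesssim1$.
For small $c$, the right side of \eqref{Fint} is at most $\CF(0)+1$.
The first inequality of \eqref{Flow} and Lemma \ref{lemm:sobolev} (2) then give $B\le C$ with $C$ independent of $M_1$.
We fix $M_1=2C$.
By the second inequality of \eqref{Flow}, \eqref{F0}, and \eqref{hyp},
$$
\int_0^{T_1}\|\Bf\|^2dt\lesssim c^{1/8}.
$$
Since $T_1\le\tau_0\vps$, Theorem \ref{theo:curv}, Gronwall's inequality, and \eqref{bernis} now yield
\begin{equation}\label{small}
\sup_{t<T_1}\big(\CE+J+\sup|\theta|^3\big)+\int_0^{T_1}Y\,dt\lesssim c^{1/8}.
\end{equation}
The equation \eqref{neck} for $\max h$ gives $\max h\le e^{\tau_0}(2K+Cc^{1/16})\vps$.
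For small $c$, every bound in \eqref{boot} is thus strictly improved, and $T_1=\min(T,\tau_0\vps)$.

\subsection{Proof of Theorem \ref{theo:main2}}
Since $h_t=a-\eta b$, Theorem \ref{theo:curv}, \eqref{traces}, \eqref{neck}, and \eqref{small} show that, for small $c$,
\begin{equation}\label{reduced}
\int_0^{T_1}\big(\|h_t-Ph+1\|_0+|m'-Pm+1|\big)\,dt\lesssim\delta^{1/2}\vps.
\end{equation}
Hence $(\bar h/\vps,m/\vps)$, as a function of $\tau=t/\vps$, stays within $C\delta^{1/2}$ of the solution of
$x'=x^2-1$, $y'=xy-1$ with the same initial value. Since $\bar h_0^2+\varsigma^2=\vps^2$, this solution is
$$
x=\tanh(\tau_1-\tau),\quad y=\frac{\sinh(\tau_1-\tau)-(\bar h_0-m_0)/\varsigma}{\cosh(\tau_1-\tau)},
$$
where $\tau_1=\arsinh(\bar h_0/\varsigma)\le\tau_0-1$.
In particular $y(\tau_0)\le-\tanh1$. As $m>0$ and $\delta$ is small, we conclude that $T=T_1<\tau_0\vps$.

By \eqref{neck}, $m(t)$ has a limit as $t\uparrow T$. Suppose that this limit is positive.
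Then $\|h\|_2$ and $\|\Bu\|_{H^1}$ are bounded by \eqref{boot}.
Furthermore, \eqref{aux3} and Lemma \ref{lemm:line} show that $\nabla U_z$, $\nabla W$, and $\nabla\omega$ belong to $L_2(0,T;L_2)$.
Since $U_r=-U/r-W$ and $V_r=U_z-\omega$, we get $\Bu\in L_2(0,T;H^2)$.
This contradicts Lemma \ref{lemm:local} (2). Hence $m(t)\to0$.

The functions $h(t)$ are uniformly Lipschitz and converge in $L_2$ by \eqref{reduced}.
They therefore converge uniformly, and $\|h(T)\|_0=\vps$.
Let $m^+(t)=\sup_{[t,T)}m$. Integrating \eqref{neck} over $(t,T)$ gives
$$
|m(t)-(T-t)|\le\frac{(T-t)m^+(t)}{\vps}+C\Big((T-t)m^+(t)\int_t^TY\,dt'\Big)^{1/2}.
$$
This implies first $m^+(t)\lesssim T-t$ and then \eqref{law}. Thus (1) is proved.

Let $\tau_*=\tau_1-\arsinh((\bar h_0-m_0)/\varsigma)$ be the zero of $y$.
We have $|y(T/\vps)|\lesssim\delta^{1/2}$ and $|y(\tau)|\ge|\tau-\tau_*|/\cosh\tau_0$ on $[0,\tau_0]$, which proves (2).
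Finally, \eqref{reduced} gives
$$
\|h(T)-\Lambda(h_0-m_0)\|_0\lesssim\delta^{1/2}\vps,\quad \Lambda=\exp\int_0^TP\,dt.
$$
Since $\|h(T)\|_0=\vps$, it follows that $\Lambda\|h_0-m_0\|_0=\vps(1+O(\delta^{1/2}))$, and (3) holds.
This completes the proof of Theorem \ref{theo:main2}.

\subsection{Proof of Theorem \ref{theo:main}}
Take the solution of Theorem \ref{theo:cyl}. Its value at $t=0$ satisfies \eqref{hyp} with $K=K_1$ and $\gamma=1/2$,
provided that $c_0\le c_1$ and $(K_1+2)c_0\le c(K_1,1/2)$.
By Theorem \ref{theo:main2}, its continuation pinches off at a finite time.
Translating this time to $0$ completes the proof of Theorem \ref{theo:main}.

\appendix
\section{}
This appendix proves Lemma \ref{lemm:local}.
The scheme is the usual one (cf. \cite{Be,PS,Sh}).
For assertion (2) we need two additions: a linear estimate which is uniform in the reference domain,
and a reparametrization which makes the transport term small.

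Let $h_*$ be smooth, with $\|h_*\|_2+\sup(1/h_*)\le B_0$.
We write $\Omega_*=\{r>h_*\}$, $\BN_*=\Be_r-h_*'\Be_z$, $\Bn_*=\BN_*/|\BN_*|$, and $g_*=|\BN_*|^{-3}$.
Constants $C$ depend only on $B_0$ and $\varrho$, while $C_*$ may depend on $h_*$.
Since $r\ge1/B_0$, the planar Sobolev inequalities apply to our axisymmetric functions.
Functions on $\Omega_*$ are extended by Stein's operator when necessary. On $(0,\tau)$ we consider
\begin{equation}\label{linear}
\left\{\begin{aligned}
\varrho\Bv_t-\dv\BS(\Bv,\pi)&=\BF,&\quad \dv\Bv&=\dv\BG&&\text{in $\Omega_*$,}\\
\BS(\Bv,\pi)\Bn_*+2g_*\xi''\Bn_*&=\Bk,&\quad \xi_t-\Bv\cdot\BN_*&=d&&\text{on $\pd\Omega_*$.}
\end{aligned}\right.
\end{equation}
Here $\Bk$ is given on $\BR^2\times\BT$. Let
\begin{align*}
\mathfrak n&=\|\Bv\|_{H^2}+\|\Bv_t\|+\|\nabla\pi\|+\|\xi\|_{5/2}+\|\xi_t\|_{3/2},\\
\mathfrak d&=\|\BF\|+\|\BG_t\|+\|\dv\BG\|_{H^1}+\|\Bk\|_{H^1}+\|\Bk_t\|_{H^{-1}}+\|d\|_{3/2}.
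\end{align*}

\begin{lemm}\label{lemm:linear}
There is $\tau_*=\tau_*(h_*)>0$ such that, if $\tau\le\tau_*$ and $\BG$, $\Bk$ vanish at $t=0$,
then \eqref{linear} has a unique solution with zero initial values, and
$$
\|\mathfrak n\|_{L_3}+\|\xi_t\|_{L_6(H^{1/2})}\le C\big(\|\mathfrak d\|_{L_3}+\|d\|_{L_6(H^{1/2})}\big).
$$
\end{lemm}

\begin{proof}
Solve the weak Dirichlet problem $\Delta\phi=\dv\BG$, $\phi|_{\pd\Omega_*}=0$.
Then $\|\nabla\phi_t\|\le\|\BG_t\|$ and $\|\nabla\phi\|_{H^2}\le C\|\dv\BG\|_{H^1}+C_*\|\BG\|$,
and the last term is absorbed for small $\tau$.
Subtracting $\nabla\phi$ from $\Bv$, we may assume that $\BG=0$.

Replace $\pd_t$ by a complex number $\lambda$ with large real part.
Let $\CN$ be the corresponding value of $\mathfrak n$, and let
$\mathcal D=\|\BF\|+\|\Bk\|_{H^1}+|\lambda|^{1/2}\|\Bk\|+\|d\|_{3/2}$. The weak form is
$$
\varrho\lambda(\Bv,\vph)+2(\BD\Bv,\BD\vph)-2\int g_*\xi''\,h_*\bar\vph\cdot\BN_*\,dz=(\BF,\vph)-\int h_*\Bk\cdot\bar\vph\,ds
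$$
for solenoidal $\vph$, with $\lambda\xi=\Bv\cdot\BN_*+d$.
For smooth data, the Lax-Milgram lemma on the solenoidal fields of $H^1$ with $\Bv\cdot\BN_*\in H^1(\BT)$ gives a solution,
which is regular by difference quotients.
Let $o(1)$ denote quantities which tend to zero as $\Re\lambda\to\infty$ for fixed $h_*$.
By interpolation, $\|\Bv\|_{H^{7/4}}+\|\xi\|_2=o(1)\CN$.

First take $\vph=\lambda\Bv$. The term containing $\xi''$ is at most $C_*|\lambda|\|\xi\|_1\|\Bv\cdot\BN_*\|_1$,
and $|\lambda|\,|\Bk|_2|\Bv|_2\le C\mathcal D\CN$ by the trace inequality. Thus
$$
\|\lambda\Bv\|^2\le C\mathcal D\CN+o(1)\CN^2.
$$
Next, let $\CL$ be the Lie derivative along $\Be_z+(h_*h_*'/r)\Be_r$, which is solenoidal and tangent to the boundary.
Then $\CL$ preserves solenoidal fields, and $h_*\CL\Bv\cdot\BN_*=(h_*\Bv\cdot\BN_*)'$.
Take $\vph=-\CL^2\Bv$. The viscous term is $2\|\BD\CL\Bv\|^2+o(1)\CN^2$.
The real part of the term containing $\xi''$ is
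$$
2\Re\int g_*\xi''\,\overline{(h_*(\lambda\xi-d))''}\,dz\ge-C_*|\lambda|\|\xi\|_1\|\xi\|_2-C\|\xi\|_{5/2}\|d\|_{3/2}.
$$
By Korn's inequality,
$$
\|\nabla\CL\Bv\|^2\le C(\mathcal D+\|\lambda\Bv\|)\CN+o(1)\CN^2.
$$
On the boundary the vorticity is $\omega=2\Bv_s\cdot\Bn_*-\Bk\cdot\Bt$, so that $\CL\Bv$ and $\Bk$ control it in $H^{1/2}$.
The first formulas of \eqref{bulk} and \eqref{pairing}, with $\Bf=\varrho\lambda\Bv-\BF$, then control $\en{r\omega}$ and $\|\nabla\pi\|$.
Up to lower order terms, $\nabla^2\Bv$ is determined algebraically by $\nabla\CL\Bv$, $\nabla\omega$, and $\dv\Bv=0$.
The normal stress condition and $\int\xi''dz=0$ control $\xi''$ in $H^{1/2}$, and the last equation controls $\lambda\xi$ in $H^{3/2}$.
Hence
$$
\CN\le C(\|\nabla\CL\Bv\|+\|\lambda\Bv\|+\mathcal D)+o(1)\CN,
$$
and so $\CN\le C\mathcal D$ for $\Re\lambda\ge\lambda_*(h_*)$.

Write $\Bk=(\lambda+1-\Delta)^{-1}\Bk'$, so that $\|\Bk\|_{H^1}+|\lambda|^{1/2}\|\Bk\|\le C\|\Bk'\|_{H^{-1}}$.
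The operator $\lambda\pd_\lambda$ applied to the solution gives a solution of the same problem, with data already estimated.
Mikhlin's theorem in Hilbert spaces therefore gives the estimate of $\mathfrak n$ in $L_3$ when $\lambda_*\tau\le1$.
The estimate in $L_6(H^{1/2})$ follows from the last equation of \eqref{linear},
and uniqueness follows by testing with $\Bv$.
\end{proof}

\begin{proof}[Proof of Lemma $\ref{lemm:local}$]
{\bf Step 1}: the transformation.
Let $Z(x,t)$ be a given family of diffeomorphisms of $\BT$ close to the identity, and let $\xi=(h-h_*)\circ Z$.
We map $\Omega_*$ onto $\Omega_t$ by ${\rm id}+\Theta$,
where $\Theta$ has bounded support and extends the boundary displacement $g=(h_*\circ Z-h_*+\xi,\,Z-x)$.
The extension is linear and satisfies
$$
\|\Theta\|_{H^{s+1/2}}\le C\|g\|_s\quad(1/2\le s\le2),\qquad \|\Theta\|_{H^3}\le C\|g\|_{5/2}+C_*\|g\|_2.
$$
To construct it, cut off the Poisson extension on $\{y>0\}$ and transport it by $(y,x)\mapsto(y+h_*^y(x),x)$,
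where $h_*^y$ is $h_*$ mollified at the scale $y/C$.
This map is bi-Lipschitz and locally of class $H^{5/2}$, with bounds depending only on $B_0$.

Let $(\Bv,\pi)$ be the pull-back of $(\Bu,p)$, and let $b$ now be the axial component of $\Bv$ on $\pd\Omega_*$.
After the stress condition is split into its tangential and normal parts, \eqref{NS} takes the form \eqref{linear} with
\begin{gather*}
\BF=\sa\,(\nabla^2\Bv,\nabla\pi)+\sbb\,(\nabla^2\Theta,\Theta_t,\Bv)\nabla\Bv,\quad
\BG=\sa\Bv,\quad \dv\BG=\sa\nabla\Bv,\\
\Bk=\sa\,(\nabla\Bv,\nabla^2\Theta)+\Bk_*,\quad
d=b\,(h_*'-h_*'\circ Z)-(b-Z_t)\,\xi'/Z'.
\end{gather*}
Here $\sa$ and $\sbb$ are smooth functions of $(\Theta,\nabla\Theta)$ and of an extension of $\Bn_*$ which is bounded in $H^{3/2}_{\rm loc}$,
and $\sa$ vanishes with $(\Theta,\nabla\Theta)$.
The term $\Bk_*$ is a smooth function of position and of $(\Theta,\nabla\Theta)$, depending on $h_*$.

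Suppose that $\|\xi\|_{11/6}+\sup|b-Z_t|\le\vartheta$ and that $\|Z-x\|_2$ is small in terms of $h_*$ and $\vartheta$.
Then $\|\sa\|_{L_\infty}+\|\nabla\sa\|_{L_3}\le C\vartheta$, and we claim that
\begin{equation}\label{tame}
\mathfrak d\le C\vartheta\,\mathfrak n_1+C'(1+\mathfrak n_1^{1/2}),\quad
\mathfrak n_1=\mathfrak n+\|Z-x\|_{5/2}+\|Z_t\|_{3/2},
\end{equation}
where $C'$ depends on $h_*$ and on a bound for $\|\Bv\|_{H^1}+\|\xi\|_2+\|(\xi_t,Z_t)\|_{1/2}$.
Indeed, $\nabla^2\Theta$, $\Theta_t$, and $\Bv$ are bounded by $C'$ in $L_4$, $\nabla\Theta_t$ is bounded by $C'$ in $L_2$, and
$\|\nabla\Bv\|_{L_4}+\|\Bv\|_{L_\infty}\le C'\mathfrak n^{1/2}$.
This treats $\BF$, $\BG$, and $\|\Bk\|_{H^1}$. For $\Bk_t$ we set $\Bw=(\Bv,\nabla\Theta)$, write
$$
\pd_t(\sa\nabla\Bw)=\sa_t\nabla\Bw+\nabla(\sa\Bw_t)-(\nabla\sa)\Bw_t,
$$
and use the local embeddings $L_{4/3}\subset L_{6/5}\subset H^{-1}$.
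For $d$ we use $\|fg\|_{3/2}\le C(\sup|f|\,\|g\|_{3/2}+\sup|g|\,\|f\|_{3/2})$.
We fix $\vartheta$ small in terms of $B_0$ and $\varrho$ only.

{\bf Step 2}: existence.
Suppose that $(\Bv^0,\pi^0,\xi^0,Z^0)$ belongs to the solution class,
satisfies the divergence and stress conditions, and has $\xi^0$ and $Z^0-x$ as small as in Step 1.
Put $Z=Z^0(0)+tb_0$, where $b_0$ is smooth and uniformly close to $b|_{t=0}$.
We seek the solution as the sum of $(\Bv^0,\pi^0,\xi^0)$ and a correction with zero initial values.
The correction solves \eqref{linear}, and its data $\BG$ and $\Bk$ vanish at $t=0$.

At the zero correction, the norm of the data tends to zero with $\tau$.
Elements of the solution class are H\"older continuous in time with values in $(H^1\cap L_\infty)\times H^2$,
and $\|\xi_t\|_{L_3(H^{1/2})}\le\tau^{1/6}\|\xi_t\|_{L_6(H^{1/2})}$.
Hence the estimates of Step 1, applied to differences, bound the Lipschitz constant of the data by $C\vartheta+o(1)$
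as $\tau$ and the norm of the correction tend to zero.
Lemma \ref{lemm:linear} and the contraction principle give a solution.

For the given data, we choose $h_*$ close to $h_0$ and $Z^0=x$, and take $\Bv^0$ and $\xi^0$ independent of time.
We choose $\pi^0\in H^1$ so that the normal stress condition holds. This proves existence.
The same contraction estimate applies near any time of any solution, which proves uniqueness.
For smoothness we use the parameter trick (cf. \cite{PS}), with the initial time of the step taken as $0$.
The functions $(\Bu,p,h)(r,z+\mu_1t,(1+\mu_2)t)$ solve a problem which depends smoothly on $(\mu_1,\mu_2)$.
By the implicit function theorem, $h$ is smooth for $t>0$.
Then $(\Bu,p)$ has smooth stress data on a smooth moving boundary, and the usual bootstrap completes the proof of (1).

{\bf Step 3}: continuation.
Suppose that $T<\infty$ and that the quantity in (2) is finite.
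Then $h_t$ is bounded in $H^{1/2}$, so that $h(t)$ converges in $H^{11/6}$ as $t\uparrow T$.
Mollifications of the limit satisfy our conditions with a fixed $B_0$.
We can thus fix $\vartheta$ first and then choose $h_*$ with $\|h(T)-h_*\|_{11/6}\le\vartheta/8$.

Let $\widetilde b(z,t)=V(h,z,t)$, which belongs to $L_\infty(H^{1/2})\cap L_2(H^{3/2})$.
Let $b_\Lambda$ be its Fourier series truncated at the frequency $\Lambda(t)=C\vartheta^{-1}(1+\|\widetilde b(t)\|_{3/2})$. Then
$$
\sup|\widetilde b-b_\Lambda|\le\vartheta/2,\quad \|b_\Lambda\|_{5/2}\le C\vartheta^{-1}(1+\|\widetilde b\|_{3/2}^2)\in L_1(0,T).
$$
Define $Z$ by $Z_t=b_\Lambda(Z,t)$ and $Z(x,t_0)=x$.
Then $\sup_{[t_0,T)}\|Z-x\|_{5/2}\to0$ as $t_0\uparrow T$, and $\|Z_t\|_s\le C\|\widetilde b\|_s$ for $s=1/2,3/2$.
For $t_0$ close to $T$, \eqref{tame} therefore holds on $(t_0,T)$ with a fixed $C'$ and with $\mathfrak n_1\le C(1+\mathfrak n)$.

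We subtract the values at $t_0$, where the solution is smooth, and apply Lemma \ref{lemm:linear} on $(t_0,T')$.
Absorbing the terms in $\mathfrak n$, we bound $\|\mathfrak n\|_{L_3(t_0,T')}$ independently of $T'<T$.
The solution thus belongs to the solution class up to $T$.
The even reflection of $(\Bv,\pi,\xi,Z)$ across $t=T$ satisfies the divergence and stress conditions.
Step 2 then extends the solution beyond $T$, which is a contradiction. This completes the proof of Lemma \ref{lemm:local}.
\end{proof}

\end{document}
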